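\documentclass{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\IP[2]{\langle#1,#2\rangle}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathcal{E}}
\newcommand\NN{\mathcal{N}}
\newcommand\OO{\mathcal{O}}
\newcommand\UU{\mathbf{U}}
\newcommand\VV{\mathbf{V}}
\newcommand\nn{\mathfrak{n}}
\newcommand\In{\mathrm{in}}
\newcommand\Out{\mathrm{out}}
\newcommand\Ht{\operatorname{ht}}
\newcommand\wt{\operatorname{wt}}

\begin{document}

\title[Finite quotients of affine-free Artin--Tits groups]{Residual finiteness of Artin--Tits groups with no affine parabolic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
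We prove that an Artin--Tits group with no irreducible affine parabolic subgroup of rank at least three is residually finite, and that its parabolic subgroups are separable. This covers all Artin--Tits groups of type~FC.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Artin--Tits group}~$A$ of a Coxeter matrix $(m_{st})$ on a finite set~$S$ has generators~$\sigma_s$, and a relation $\sigma_s\sigma_t\cdots = \sigma_t\sigma_s\cdots$, with $m_{st}$ letters on each side, whenever $m_{st}$ is finite. Killing the squares~$\sigma_s^2$ gives the Coxeter group~$W$ and an exact sequence $1 \to P \to A \to W \to 1$, whose kernel is the \emph{pure} group. A \emph{parabolic subgroup} of~$A$ is a conjugate of some $A_I = \langle \sigma_s \mid s \in I\rangle$.

If $W$ is finite, it is a finite quotient from which $A$ can be rebuilt. Dehornoy~\cite{Deh} asked for similar quotients of other Garside groups, and found them for the structure groups of involutive solutions of the Yang--Baxter equation. If $W$ is infinite, finite quotients are lacking already for~$A$. The group~$W$ has many, being linear, but none of them sees~$P$. The basic problem is the following.

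\begin{question}\label{Ques}
Is every Artin--Tits group residually finite, that is, does each nontrivial element survive in a finite quotient?
\end{question}

The question is still recorded as open in~\cite{Liu}. Call $A$ \emph{affine-free} if no subset of~$S$ with three or more elements generates an irreducible affine Coxeter group. This is the case when $A$ is of \emph{type~FC}, meaning that every subset of~$S$ with no infinite label generates a finite subgroup of~$W$. It is also the case when $W$ is word hyperbolic. We prove:

\begin{theorem}\label{Main}
Every affine-free Artin--Tits group is residually finite, and each of its parabolic subgroups is an intersection of subgroups of finite index. In particular, this holds for every Artin--Tits group of type~FC.
\end{theorem}

By the theorems of Mal'cev and Baumslag, these groups are then Hopfian and have residually finite automorphism groups. We do not settle Question~\ref{Ques} in the presence of affine subgroups; Section~\ref{Example} shows where the method stops.

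Residual finiteness was known for finite~$W$ by linearity \cite{CoW, Dig}, for even groups of type~FC~\cite{BMP}, which include the right-angled ones, for certain groups assembled along retracts~\cite{BJP}, and for certain two-dimensional groups~\cite{Jan}. Our proof has two independent parts. Sections~\ref{Connections} and~\ref{Cubes} show that a homomorphism of~$P$ that is ramified along finitely many walls can be made periodic, and so turned into a homomorphism of a finite index subgroup of~$A$. They rest on the cubulation of~$W$ \cite{NiR, CaM} and on separability in special groups \cite{HW1, HW2, Rey}. Section~\ref{Quantum} shows that such homomorphisms separate the elements of~$P$. It uses two recent preprints, one on a categorical action of~$A$~\cite{OAI} and one on braid symmetries of quantum groups~\cite{KK1}. We state there what we take from them.

\section{The connection of a homomorphism}\label{Connections}

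We begin by translating homomorphisms into families of cocycles on the Cayley complex of~$W$. These can be cut and pasted.

Let $V$ be a real vector space with basis $(\alpha_s)_{s \in S}$. Put $\IP{\alpha_s}{\alpha_t} = -2\cos(\pi/m_{st})$ if $m_{st}$ is finite, and $\IP{\alpha_s}{\alpha_t} = -3$ otherwise. The usual theory of roots applies to this form, see~\cite{BrH}. A \emph{wall} is a pair of opposite roots, and we denote it by either of them. Two distinct walls $\beta, \beta'$ \emph{cross} if their reflections generate a finite group. This is equivalent to $|\IP\beta{\beta'}| < 2$, and $\IP\beta{\beta'}$ takes finitely many values on crossing pairs.

Let $X$ be the Cayley $2$-complex of~$W$, with edges $\{w, ws\}$ and one polygon for each coset of a finite subgroup $\langle s, t\rangle$, $s \ne t$. The \emph{root} of the oriented edge $(w, ws)$ is~$w\alpha_s$. Around a polygon one reads a finite dihedral root system in cyclic order, so distinct walls of a polygon cross. A word $\sigma_{s_1}^{\varepsilon_1} \cdots \sigma_{s_k}^{\varepsilon_k}$, with $\varepsilon_j = \pm1$, determines the path $1, s_1, s_1s_2, \dots$ in~$X$.

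Write $\bar g$ for the image in~$W$ of $g \in A$. A \emph{meridian} of the wall~$\beta$ is an element $g\sigma_s^2g^{-1}$ with $\bar g\alpha_s = \pm\beta$. A homomorphism defined on~$P$ is \emph{ramified} along~$\beta$ if it is nontrivial on some meridian of~$\beta$.

Fix a finite set of roots~$F$ with $F = -F$, and a positive integer~$N$. Roots have coordinates in the ring~$\OO$ generated by the numbers $\IP{\alpha_s}{\alpha_t}$, which is free of finite rank over~$\ZZ$. Let $W(N)$ be the finite index normal subgroup of~$W$ that acts trivially on~$(\OO/N\OO)^S$. We shall often use the following remark: if two scalars or vectors lie in a finite set that does not depend on~$N$, then, for $N$ large, they are congruent modulo~$N$ only if they are equal. In particular, we assume that each root is congruent to at most one element of~$F$, which we call its \emph{label}. The group~$W(N)$ preserves labels.

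Throughout, $U$ denotes a subspace of~$V$ spanned by a subset of~$F$. A \emph{$U$-root} is a root that has a label lying in~$U$, and we speak likewise of $U$-walls and $U$-edges.

\begin{definition}
Let $Z$ be a subcomplex of~$X$ and $Q$ a group. A \emph{$U$-connection} on~$Z$ is a family of maps~$a_y$ from the oriented edges of~$Z$ to~$Q$, indexed by the linear forms~$y$ on~$V$ that vanish on no element of~$F$, such that:

(i) each $a_y$ is a cocycle: opposite edges have inverse values, and the product around each polygon of~$Z$ is~$1$;

(ii) if $e$ is a $U$-edge with label~$\alpha$, then $a_y(e)$ depends only on the sign of~$y(\alpha)$; if $e$ is any other edge, then $a_y(e)$ does not depend on~$y$.
\end{definition}

We write $a^{+1}(e)$ and $a^{-1}(e)$ for the two values in~(ii), which are equal if $e$ is not a $U$-edge. The \emph{holonomy} of a word $\sigma_{s_1}^{\varepsilon_1} \cdots \sigma_{s_k}^{\varepsilon_k}$ whose path $e_1, \dots, e_k$ lies in~$Z$ is $a^{\varepsilon_1}(e_1) \cdots a^{\varepsilon_k}(e_k)$. The connection is \emph{invariant} under a subgroup~$H$ of~$W(N)$ if $H$ preserves~$Z$ and $a_y(he) = a_y(e)$ holds for all $h \in H$ and all $y, e$.

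\begin{lemma}\label{FromHom}
Let $\rho : P \to Q$ be ramified only along walls of~$F$, let $U$ be the span of~$F$, and let $Z$ be finite. For $N$ large, there is a $U$-connection on~$Z$ such that every word representing an element~$g$ of~$P$, and with path in~$Z$, has holonomy~$\rho(g)$.
\end{lemma}

\begin{proof}
For $N$ large, an edge of~$Z$ has a label only if its root lies in~$F$. Choose lifts $[w] \in A$ of the elements of~$W$, with $[1] = 1$, and put $a^\varepsilon(w, ws) = \rho([w]\sigma_s^\varepsilon[ws]^{-1})$. This does not depend on~$\varepsilon$ when $w\alpha_s \notin F$, so it defines maps~$a_y$ satisfying~(ii), and holonomies telescope as required.

Opposite edges have inverse values. Consider a $2m$-gon of type~$\{s, t\}$, and perturb $y$ so that it vanishes on none of its roots. Then $y$ is positive on $m$~consecutive roots and negative on the others. From a suitable vertex, the boundary thus reads an alternating word of length~$m$ in $\sigma_s, \sigma_t$, followed by the inverse of such a word. This is trivial in~$A$.
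\end{proof}

Choosing exponents by means of a linear form is the device behind Mikado braids, see~\cite{DiG}. Here we use all linear forms at once.

\begin{lemma}\label{ToHom}
For $N$ large, the holonomy of a $U$-connection on~$X$ that is invariant under $\Gamma \subseteq W(N)$ induces a homomorphism from the preimage of~$\Gamma$ in~$A$ to~$Q$.
\end{lemma}

\begin{proof}
Inserting $\sigma_s^{\varepsilon}\sigma_s^{-\varepsilon}$ does not change the holonomy, since opposite edges have opposite labels. The two sides of a braid relation follow the two halves of a polygon. They carry the same roots $\beta_1, \dots, \beta_m$, which lie in an open half-plane. By~(i), it is enough to find~$y$ that is positive on the labels of these roots.

This is clear if at most one has a label. Otherwise, let two of them, $\beta$ and~$\beta'$, have labels $\alpha$ and~$\alpha'$. As $N$ is large, we have $\IP\alpha{\alpha'} = \IP\beta{\beta'}$, so $\alpha$ and~$\alpha'$ are independent. Each~$\beta_j$ satisfies a relation $n\beta_j = \lambda\beta + \lambda'\beta'$, with $n \ge 1$ and $\lambda, \lambda' \in \OO$ taken from a finite list. Its label, if any, satisfies the same relation with $\alpha, \alpha'$ modulo~$N$, hence exactly. So labelling is the restriction of an injective linear map on the plane, and $y$ exists.

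The holonomy therefore depends only on the element of~$A$ represented. By invariance, it is multiplicative on the preimage of~$\Gamma$.
\end{proof}

\section{Using the cube complex}\label{Cubes}

In this section $A$ is affine-free. Let $C$ be the Niblo--Reeves complex of~$W$~\cite{NiR}. It is a locally finite, finite-dimensional CAT(0) cube complex on which $W$ acts properly, and its vertex set contains~$W$. Its hyperplanes are the walls, with the same notions of crossing and of separation as in~$X$. Since $A$ is affine-free, the action is cocompact~\cite{CaM}. It is also virtually special~\cite{HW2}. We write $d(v, v')$ and $d(v, \beta)$ for the number of walls separating a vertex~$v$ from a vertex~$v'$ or from a wall~$\beta$.

For a convex subcomplex~$Y$ of~$C$, let $Y^{[r]}$ be its $r$th cubical neighbourhood, which is convex again~\cite{HW1}. Let $X_r(Y)$ be the full subcomplex of~$X$ spanned by $W \cap Y^{[r]}$. It contains all geodesics of~$X$ between its vertices. As geodesics with the same ends are related by braid moves, it is simply connected or empty.

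A set of walls~$\EE$ cuts~$C$ into convex subcomplexes, the \emph{$\EE$-regions}: two vertices lie in the same region if no wall of~$\EE$ separates them. For the set of $U$-walls we say \emph{$U$-regions}. A subgroup of~$W$ is \emph{convex} if it preserves a convex subcomplex and acts cocompactly on it. Stabilizers of walls are convex. If $\EE$ is invariant under a finite index subgroup~$\Gamma$, the stabilizer in~$\Gamma$ of an $\EE$-region acts cocompactly on it. The same goes for the convex subcomplex spanned by the edges that join two given regions.

\begin{lemma}\label{Separate}
Let a finite index subgroup~$W'$ of~$W$ act on a set with convex stabilizers, let $H \subseteq W'$ be convex, and let $\Omega$ be a finite union of $H$-orbits. There is a finite index normal subgroup~$\Gamma$ of~$W'$ such that points of~$\Omega$ in the same $\Gamma$-orbit are in the same $H$-orbit. Given $H_0$ of finite index in~$H$, we may also require $\Gamma \cap H \subseteq H_0$.
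\end{lemma}

\begin{proof}
In a virtually special group, the product of two convex subgroups is closed in the profinite topology \cite[Theorem~A.1]{Rey}. Let $c$ have stabilizer~$K$. If $wc \notin Hc$, then $w \notin HK$, whence $w \notin \Gamma HK$ for some~$\Gamma$. Apply this to the finitely many pairs of representatives of $H$-orbits in~$\Omega$. The last assertion holds because $H_0$ is convex, hence closed.
\end{proof}

For a set of walls~$\Lambda$, a \emph{$\Lambda$-path} is an edge path in~$C$ that crosses only walls of~$\Lambda$. The next lemma closes up a subcomplex in the directions of~$\Lambda$. Its proof adapts the canonical completion of~\cite{HW1}.

\begin{lemma}\label{Saturate}
Let $Y$ be a convex subcomplex with cocompact stabilizer, let $\Gamma$ have finite index in~$W$, and let $\Lambda$ be a $\Gamma$-invariant set of walls. There is a set of walls~$\EE$, disjoint from~$\Lambda$ and invariant under a finite index subgroup, such that $Y$ lies in one $\EE$-region~$Y^+$ and each vertex of~$Y^+$ is joined to~$\Gamma Y$ by a $\Lambda$-path.
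\end{lemma}

\begin{proof}
We may shrink~$\Gamma$. By Lemma~\ref{Separate}, we arrange that no $\Gamma$-translate of a wall bounding~$Y$ crosses~$Y$. Call the $\Gamma$-orbit of a wall its \emph{type}. Up to~$W$, there are finitely many pairs of edges with a common vertex. So, if we take $\Gamma \subseteq W(n)$ with $n$ large, two such edges have distinct types. Moreover, if their types contain crossing walls, then they span a square, because the two inner products involved are congruent modulo~$n$, hence equal.

Let $G$ be the right-angled Coxeter group on the set of types, in which two types commute when they contain crossing walls. For a set of types~$J$, let $G_J$ be the subgroup it generates. Let $G^x$ be the subgroup generated by the types that commute with~$x$, including~$x$. Define $v \cdot x$ to be the other end of the edge of type~$x$ at~$v$ if there is one, and $v$ otherwise. By the first paragraph, this is a right action of~$G$ on the vertices of~$C$, and it commutes with~$\Gamma$. Fix a vertex~$o$ of~$Y$. Reading the types along a path from~$o$ to~$v$ gives a well-defined element~$\lambda(v)$ of~$G$, with $v = o \cdot \lambda(v)$. If $I$ is the set of types of the walls crossing~$Y$, the vertex set of~$Y$ is $o \cdot G_I$.

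View $\Lambda$ as a set of types, and let $\pi : G \to G_\Lambda$ be the retraction that kills the other types. Let $K$ be the kernel of the action of~$G$ on the finite set of $\Gamma$-orbits of vertices, and put $G^\circ = K \cap \pi^{-1}(K)$. Then $\pi$ induces an endomorphism of the finite group~$G/G^\circ$. Declare the wall of an edge of type~$x$ at~$v$ to be \emph{outside}~$\EE$ if
$$x \in \Lambda, \qquad\text{or}\qquad x \in I \text{ and } \lambda(v) \in G^\circ G_I G^x.$$
Along the wall, $\lambda(v)$ changes by elements of~$G^x$, so the condition depends on the wall only. It is invariant under the kernel of the homomorphism $\Gamma \to G/G^\circ$ given by $\gamma \mapsto \lambda(\gamma o)$. No wall of~$\EE$ crosses~$Y$.

We claim that $\lambda(v) \in G^\circ G_I G_\Lambda$ for every vertex~$v$ of~$Y^+$. This holds for~$o$. Assume it for~$v$, and cross an edge of type~$x$ whose wall is outside~$\EE$. The case $x \in \Lambda$ is clear. Otherwise we have $x \in I$ and, modulo~$G^\circ$, we have $\lambda(v) = gl = g'h$ with $g, g' \in G_I$, $l \in G_\Lambda$ and $h \in G^x$. Then $l = \pi(l) = \pi(g^{-1}g')\pi(h)$, and $\pi(h)$ commutes with~$x$. Hence $\lambda(v)x = g\,\pi(g^{-1}g')\,x \cdot \pi(h)$ lies in~$G_IG_\Lambda$ modulo~$G^\circ$, which proves the claim.

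So $v$ lies in $o \cdot G^\circ G_I G_\Lambda$, and $o \cdot G^\circ G_I$ is contained in~$\Gamma Y$.
\end{proof}

The next lemma is the reason for the value~$-3$ in the form. Related estimates are in~\cite{Cap}.

\begin{lemma}\label{Growth}
For all $\kappa \ge 2$ and~$k$, there is~$r$ such that, if $d(v, \beta) \ge r$, then more than $k$ walls~$b$ with $|\IP b\beta| > \kappa$ separate $v$ from~$\beta$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of positive roots~$\beta$ with $\IP\beta{\alpha_s} \le \kappa$ for all~$s$. We first show that $\Sigma$ is finite. Only finitely many roots have bounded height. So, if $\Sigma$ were infinite, a sequence $\beta/\Ht\beta$ would converge to a nonzero vector $\delta \ge 0$ with $\IP\delta\delta = 0$ and $\IP\delta{\alpha_s} \le 0$ for all~$s$. This forces $\IP\delta{\alpha_s} = 0$ on the support of~$\delta$. By the Perron--Frobenius theorem, the form is positive semidefinite and degenerate on each connected component of the support. Such a component has no entry~$-3$, so it is irreducible affine of rank at least three. This is excluded.

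Let $w$ be an element of~$W$ closest to~$v$; the distance $d(v, w)$ is bounded. Choose the sign of~$\beta$ so that $w^{-1}\beta$ is positive. If $w^{-1}\beta \notin \Sigma$, there is~$s$ with $\IP\beta{w\alpha_s} > \kappa$. The wall~$w\alpha_s$ does not cross~$\beta$, and, by the depth formula of~\cite{BrH}, the vertex~$ws$ is closer than~$w$ to the wall~$\beta$ in~$X$. Repeating this, we find a shortest path in~$X$ from~$w$ to~$\beta$ whose walls~$b$, apart from a bounded number at the end, satisfy $|\IP b\beta| > \kappa$. These walls separate $w$ from~$\beta$, and all but at most $d(v, w)$ of them separate $v$ from~$\beta$.
\end{proof}

For a wall~$b$, let $U(b)$ be the span of the labels of the $U$-walls that cross~$b$. Let $\Lambda_U$ be the set of walls with $U(b) = U$. Both notions are invariant under~$W(N)$. We now show that the arrangement of $U$-walls looks the same from all points of a $\Lambda_U$-path.

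\begin{lemma}\label{Partner}
For every~$k$ there is~$k'$ such that the following holds for $N$ large. Let $v$ and~$v'$ be joined by a $\Lambda_U$-path, and let $(w_t)$ be a closed path in~$X$ of length at most~$k$, with $d(w_t, v) \le k$ for all~$t$. Then there is a closed path~$(w'_t)$ in~$X$ of the same length such that, for all~$t$, we have $d(w'_t, v') \le k'$, and $w_t, w'_t$ lie in the same $U$-region.
\end{lemma}

\begin{proof}
Let $b \in \Lambda_U$ and let $\beta$ be a $U$-root. The label of~$\beta$ is a linear combination of labels of roots that cross~$b$, with coefficients from a finite list. So there are an integer $n \ge 1$ and a finite set $E \subseteq \OO$, independent of $N$, $b$ and~$\beta$, such that $n\IP b\beta$ is congruent modulo~$N$ to an element of~$E$. Choose $\kappa \ge 2$ bounding the absolute values of the elements of~$E$, and let $r_0 > k$ be given by Lemma~\ref{Growth}.

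We claim that a $U$-wall~$\beta$ within distance~$k$ of some vertex~$u$ of the $\Lambda_U$-path satisfies $d(v', \beta) < r_0$. If not, the path has a vertex~$u'$ with $d(u', \beta) = r_0$. One of the walls~$b$ provided by Lemma~\ref{Growth} for~$u'$ does not separate $u$ from~$\beta$. It then separates $u$ from~$u'$, so it lies in~$\Lambda_U$. As $b$ and~$\beta$ are within distance~$r_0$ of~$u'$, the number $\IP b\beta$ lies in a finite set independent of~$N$. For $N$ large we get $n\IP b\beta \in E$, which contradicts $|\IP b\beta| > \kappa$.

A wall that separates $v'$ from some~$w_t$ separates $v$ from~$v'$ or from~$w_t$. By the claim, every $U$-wall of this kind is within distance~$r_0$ of~$v'$.

Define $r_0 < r_1 < \dots < r_{|F|+1} = k'$ as follows. The \emph{$j$-trace} of a closed path records the side of each of its vertices with respect to each wall within distance~$r_j$ of~$v'$. Closed paths of~$X$ of length at most~$k$ have finitely many $j$-traces. Choose $r_{j+1}$ so that each of these is the trace of a closed path within distance~$r_{j+1}$ of~$v'$. By cocompactness the choice can be made independently of~$v'$, and it does not involve~$N$.

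For $N$ large, distinct roots within distance~$k'$ of~$v'$ are not congruent, so at most $|F|$ of them have a label. Hence, for some~$j$, no $U$-wall has its distance from~$v'$ in $(r_j, r_{j+1}]$. Take for $(w'_t)$ a closed path within distance~$r_{j+1}$ of~$v'$ with the same $j$-trace as~$(w_t)$. A $U$-wall within distance~$r_j$ of~$v'$ has $w_t$ and~$w'_t$ on the same side. Any other $U$-wall has both on the side of~$v'$.
\end{proof}

Call a connection on~$X_r(Y)$ \emph{periodic} if it is invariant under a subgroup of~$W(N)$ that preserves~$Y$ and acts cocompactly on it. On $X = X_0(C)$, this means invariance under a finite index subgroup. The next result is the heart of the paper.

\begin{proposition}\label{Extend}
For all $U$ and~$r$, there is $r' \ge r$ such that the following holds for $N$ large. Let $Y$ be any convex subcomplex of~$C$, and let $a$ be any periodic $U$-connection on~$X_{r'}(Y)$ with values in a finite group~$Q$. Then some periodic $U$-connection on~$X$, with values in~$Q$, agrees with~$a$ on~$X_r(Y)$.
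\end{proposition}

\begin{proof}
We use induction on $\dim U$. Let $U_1, \dots, U_m$ be the proper subspaces of~$U$ that are spanned by subsets of~$F$; for $U = 0$ we have $m = 0$. Put $p_m = 0$, and let $p_{i-1}$ be the radius that the induction hypothesis gives for $U_i$ and~$p_i$. Let $l \ge 2$ bound the lengths of the polygons. Let $k'$ be given by Lemma~\ref{Partner} for $k = p_0\dim C + l$, and put $r' = r + k'$. These choices impose finitely many lower bounds on~$N$, and none depends on $Y$, $Q$ or~$a$. Let $Z = X_{r'}(Y)$, and let $H$ be a group witnessing that $a$ is periodic.

\emph{Step 1: normalization.} For a function~$u$ from the vertices to~$Q$, replacing $a_y(w, w')$ with $u(w)^{-1}a_y(w, w')u(w')$ gives another $U$-connection. The part of~$Z$ in a given $U$-region is simply connected or empty, and $a_y$ does not depend on~$y$ there. So, on this part, some function~$u$ makes the connection trivial, and there are only finitely many such functions. The parts fall into finitely many $H$-orbits and have convex stabilizers. By Lemma~\ref{Separate}, after passing to a finite index subgroup of~$H$, each stabilizer fixes the corresponding functions. We can then choose $u$ to be $H$-invariant on all of~$Z$.

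By Lemma~\ref{Separate} again, $u$ extends to a function on~$W$ that is invariant under a finite index subgroup. So the modification can be undone at the end of the proof, and we may assume that $a$ is trivial on all edges other than $U$-edges.

Define the \emph{facet} of a $U$-edge to be the ordered pair of $U$-regions containing its ends. It determines the root of the edge. Two edges of~$Z$ with the same facet lie, with opposite orientations, on a loop of~$Z$ that has no other $U$-edge. As $Z$ is simply connected, $a_y(e)$ depends only on~$y$ and the facet of~$e$.

\emph{Step 2: crossing the walls of~$\Lambda_U$.} Apply Lemma~\ref{Separate}, with $W' = W(N)$, to the facets of the edges of~$Z$. With the resulting group~$\Gamma$, each $a_y$ extends to a $\Gamma$-invariant function on the $\Gamma$-translates of these facets. Apply Lemma~\ref{Saturate} to $Y^{[r]}$, $\Gamma$ and~$\Lambda_U$, to get $\EE$ and~$Y^+$.

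Consider the boundary of a polygon of~$X_{p_0}(Y^+)$, or an edge of it travelled back and forth. This closed path is within distance~$k$ of a vertex of~$Y^+$, which a $\Lambda_U$-path joins to~$\gamma Y^{[r]}$ for some $\gamma \in \Gamma$. By Lemma~\ref{Partner}, a closed path in~$\gamma Z$ visits the same sequence of $U$-regions. It follows that $a_y$ is defined on the facet of every $U$-edge of~$X_{p_0}(Y^+)$. Give the other edges the value~$1$. Since $\gamma Z$ is simply connected, the product around each polygon is~$1$. We have obtained a periodic $U$-connection on~$X_{p_0}(Y^+)$ that agrees with~$a$ on~$X_r(Y)$. Note that $X_r(Y)$ is contained in~$X_0(Y^+)$.

\emph{Step 3: crossing the other walls.} Put $\EE_i = \{b \in \EE \mid U(b) = U_i\}$. As $\EE$ is disjoint from~$\Lambda_U$, these sets partition~$\EE$. They are invariant under some finite index subgroup~$\Gamma'$ of~$W(N)$. Let $Y_i$ be the $(\EE_{i+1} \cup \dots \cup \EE_m)$-region containing~$Y^+$, so that $Y_0 = Y^+$ and $Y_m = C$. Suppose that we have a periodic $U$-connection on~$X_{p_{i-1}}(Y_{i-1})$, which we still call~$a$. We shall build one on~$X_{p_i}(Y_i)$ that agrees with it on~$X_0(Y_{i-1})$. Doing so for $i = 1, \dots, m$ completes the proof.

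Choose a linear form~$y_0$ that vanishes on~$U_i$ and on no element of $F \setminus U_i$. Put $a'_y = a_{y_0 + \epsilon y}$, with $\epsilon > 0$ small. Then $a'$ is a periodic $U_i$-connection, and it differs from~$a$ only on edges with a label in $U \setminus U_i$. By induction, some periodic $U_i$-connection~$c$ on~$X$ agrees with~$a'$ on~$X_{p_i}(Y_{i-1})$.

Let $\mathcal B$ be the set of walls of~$\EE_i$ that cross~$Y_i$, and let $D$ be the $\mathcal B$-region containing~$Y_{i-1}$. Then $D \cap Y_i = Y_{i-1}$. No wall crossing~$Y_i$ separates a vertex from its nearest point in~$Y_i$, so we have
$$D \cap Y_i^{[p_i]} \subseteq Y_{i-1}^{[p_i]}.$$
By Lemma~\ref{Separate}, the stabilizer of~$Y_i$ in~$\Gamma'$ has a finite index subgroup~$K$ that preserves~$c$, and in which every element stabilizing~$Y_{i-1}$ preserves~$a$. For an edge~$e$ of~$X_{p_i}(Y_i)$, put
$$a''_y(e) = \begin{cases} a_y(h^{-1}e) & \text{if both ends of $e$ lie in $hD$, with $h \in K$},\\ c_y(e) & \text{if there is no such $h$}.\end{cases}$$
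Translates of~$D$ under~$K$ are equal or disjoint, and an element of~$K$ that stabilizes~$D$ stabilizes~$Y_{i-1}$. So $a''$ is well defined. It is $K$-invariant, it satisfies~(ii), and it agrees with~$a$ on~$X_0(Y_{i-1})$.

It remains to check the polygons. On a polygon that lies in one $\mathcal B$-region, $a''$ is either~$c$ or a translate of~$a$. Consider a polygon cut by a wall $b \in \mathcal B$, and let $e$ be an edge of it that lies in some~$hD$. The wall of~$e$ crosses~$b$, so $e$ has no label in $U \setminus U_i$. Therefore
$$a''_y(e) = a_y(h^{-1}e) = a'_y(h^{-1}e) = c_y(h^{-1}e) = c_y(e).$$
Thus $a''$ coincides with~$c$ on the whole polygon, and (i) holds.
\end{proof}

\section{Using quantum groups}\label{Quantum}

In this section $A$ is arbitrary. We construct enough representations of~$P$ that are ramified along finitely many walls.

We first state what we take from~\cite{OAI}. Consider a finite graph with vertex set~$I$, with no loops but possibly with multiple edges. It defines a symmetric generalized Cartan matrix, whose Weyl, Artin--Tits and pure groups we denote by $\tilde W$, $\tilde A$ and~$\tilde P$. Its \emph{zigzag algebra}~$R$ over~$\CC$ has idempotents~$1_i$ in degree~$0$ and two opposite arrows $h, \bar h$ per edge in degree~$1$. In degree~$2$ it has one loop per vertex, equal to~$h\bar h$ for each arrow~$h$ starting there. All other products of elements of positive degree vanish. Put $R_i = R1_i$. The \emph{twist} $\sigma_iE = \operatorname{Cone}(R_i \otimes 1_iE \to E)$ is an autoequivalence of the homotopy category of bounded complexes of graded projective modules, and the twists define an action of~$\tilde A$. By \cite[Sections~1.2, 2 and~7]{OAI}, applied to the empty subset of~$S$, there are such a graph and disjoint sets $I_s \subseteq I$, each made of pairwise nonadjacent vertices, with the following properties.

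(a) The rule $\sigma_s \mapsto \prod_{i \in I_s}\sigma_i$ defines a homomorphism $\iota : A \to \tilde A$.

(b) A $W$-equivariant linear map sends each~$\alpha_i$, $i \in I_s$, to a positive multiple of the simple root of~$s$ in the standard geometric representation of~$W$.

(c) For each $g \ne 1$ in~$A$, there is~$j$ outside $\bigcup I_s$ with $\iota(g)R_j \not\simeq R_j$.

We may assume that the graph is bipartite. Indeed, sorting graded projective modules by the parity of their degree identifies them with a block for the bipartite double cover. Each twist then becomes the product of the twists at the two lifts of its vertex, and (a)--(c) persist.

Next, let $\UU$ be the negative half of the quantum group of the graph, with generators~$f_i$. Let $T_i$ be Lusztig's symmetry~$T''_{i,1}$, and put $K_i = \UU \cap T_i^{-1}\UU$. By \cite[Chapter~38]{Lus}, we have $\UU = \bigoplus_n K_if_i^{(n)} = \bigoplus_n f_i^{(n)}T_i(K_i)$. Let $\VV = \bigotimes_{m \in \ZZ}\UU$, with almost all factors equal to~$1$. By the same chapter, the formula
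\begin{equation}\label{Regroup}
\sigma_i\Big(\bigotimes_m x_mf_i^{(n_m)}\Big) = \bigotimes_m f_i^{(n_{m-1})}T_i(x_m), \qquad x_m \in K_i,
\end{equation}
defines an isometry of~$\VV$ for the product of Lusztig's forms. The space~$\VV$ underlies the \emph{bosonic extension} of~$\UU$, and, up to conventions, these isometries are its braid symmetries. Kashiwara, Kim, Oh and Park~\cite{KK1} prove the following for every symmetrizable type.

(d) The maps~\eqref{Regroup} satisfy the braid relations. They permute a basis, called the global basis, of the $\ZZ[q^{\pm1}]$-lattice of~$\VV$ that is dual to the product of Lusztig's integral forms.

Let $B(\infty)$ be the crystal of~$\UU$. Write $\hat e_i$ and~$\hat e_i^*$ for the maximal powers of the Kashiwara operators $\tilde e_i$ and~$\tilde e_i^*$. By Saito \cite[Proposition~3.4.7]{Sai}, the map~$T_i$ on~$K_i$ respects the crystal lattice and induces $b \mapsto (\tilde f_i^*)^{\varphi_i(b)}\hat e_ib$ at $q = 0$. So \eqref{Regroup} induces an action on sequences $(b_m)$ in~$B(\infty)$ with almost all terms trivial, which in finite type is that of~\cite{Par}. The image $(b'_m)$ of~$(b_m)$ under~$\sigma_i$ is the unique sequence with
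\begin{equation}\label{Crystal}
\varepsilon_i(b'_m) = \varepsilon_i^*(b_{m-1}), \qquad \wt(\hat e_ib'_m) = s_i\wt(\hat e_i^*b_m), \qquad \hat e_i^*\hat e_ib'_m = \hat e_i\hat e_i^*b_m.
\end{equation}

Finally, a module~$M$ over the preprojective algebra has at each vertex~$i$ two maps $\Out : M(i) \to \bigoplus M(j)$ and $\In : \bigoplus M(j) \to M(i)$, the sums being over the edges at~$i$, with $\In \circ \Out = 0$. Its \emph{$i$-socle} is $\ker\Out$ and its \emph{$i$-top} is $\operatorname{coker}\In$. By~\cite{KaS}, the elements of~$B(\infty)$ are the irreducible components of the varieties of nilpotent modules. At a general point, $\varepsilon_i$ and~$\varepsilon_i^*$ are the dimensions of the $i$-socle and the $i$-top, and $\hat e_i$ and~$\hat e_i^*$ remove these.

\begin{lemma}\label{Layers}
For $g \ne 1$ in~$A$, the element~$\iota(g)$ moves some sequence in~$B(\infty)$.
\end{lemma}

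\begin{proof}
Take $j$ as in~(c), and let $E$ be a minimal complex in the $\tilde A$-orbit of~$R_j$. Write its differential as $d_1 + d_2$, with $d_1$ made of arrows and $d_2$ of loops. As in~\cite{OAI}, the \emph{level} of a summand is the sum of its cohomological and internal degrees. Let $M_m(i)$ be the multiplicity space of~$R_i$ at level~$m$. The map~$d_1$ preserves levels, and $d_1^2 = 0$ is the preprojective relation for the bipartite orientation. So each $M_m$ is a preprojective module. It is graded, hence nilpotent.

Let $\delta$ be a first order deformation of~$M_m$. We may assume it homogeneous. Its cohomological degree is then odd, because the parity of the internal degree of a summand of~$E$ determines the side of its vertex in the bipartition. We have $\delta d_1 + d_1\delta = 0$ and $\delta d_2 = d_2\delta = 0$, so $\delta$ is a chain map from~$E$ to a shift of~$E$, of total degree~$1$. The graded endomorphisms of~$E$ up to homotopy are those of~$R_j$, which have total degree $0$ or~$2$. So $\delta$ is null-homotopic. Keeping only the arrows in the homotopy relation gives $\delta = d_1\eta - \eta d_1$, where $\eta$ preserves each~$M_m(i)$. Thus $M_m$ has an open orbit, whose closure is an element~$b_m(E)$ of~$B(\infty)$.

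We now compute the modules~$M'_m$ of~$\sigma_iE$; compare the reflection functors of~\cite{BaK}. The cone adds copies of~$R_i$ indexed by $M_m(i)$ at level~$m-1$, by the source of~$\In_m$ at level~$m$, and by $M_m(i)$ at level~$m+1$. They come from the idempotent, the arrows and the loop. The first family cancels the old copies of~$R_i$. The second maps to the third by~$\In_m$. After cancelling, we get
$$M'_m(i) = \ker(\In_m) \oplus \operatorname{coker}(\In_{m-1}).$$
The new map~$\Out$ is the inclusion on the first summand and zero on the second. The first component of the new map~$\In$ is $\Out_m \circ \In_m$. Nothing changes in~$M_m$ away from~$i$.

So the $i$-socle of~$M'_m$ is the $i$-top of~$M_{m-1}$. The quotient by this socle has $\ker(\In_m)$ at~$i$, whereas $M_m$ without its $i$-top has $\operatorname{im}(\In_m)$ there, and the two dimension vectors differ by~$s_i$. Removing both socle and top from either $M'_m$ or~$M_m$ gives the same module, with $\operatorname{im}(\Out_m \circ \In_m)$ at~$i$. These are the three conditions~\eqref{Crystal}, so $E \mapsto (b_m(E))$ is equivariant.

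If $\iota(g)$ fixed the sequence of~$R_j$, the minimal complex of~$\iota(g)R_j$ would have a single summand. Twists at vertices other than~$j$ leave the summand~$R_j$ in place, so this contradicts~(c).
\end{proof}

Let $\nn$ be the negative part of the Kac--Moody algebra of the graph, and let $\nn_i$ be the sum of its root spaces other than~$\CC f_i$. Let $\NN$ and~$\NN_i$ be the corresponding pro-unipotent groups, so that $\NN = \NN_i \rtimes \exp(\CC f_i)$. At $q = 1$, the algebra~$K_i$ becomes the enveloping algebra~$\mathcal U(\nn_i)$, and $T_i$ becomes the Tits automorphism~$\tau_i$ that lifts~$s_i$. So \eqref{Regroup} becomes the action, on distributions supported at the identity, of the polynomial transformation
\begin{equation}\label{Classical}
\big(x_m\exp(t_mf_i)\big)_m \longmapsto \big(\exp(t_{m-1}f_i)\,\tau_i(x_m)\big)_m, \qquad x_m \in \NN_i,
\end{equation}
of~$\NN^{\ZZ}$. Polynomials are determined by their Taylor expansions, so \eqref{Classical} defines an action of~$\tilde A$. In finite type, faithfulness on~$\VV$ is proved in~\cite{KK2} by Garside theory.

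\begin{lemma}\label{Ramified}
For every $g \ne 1$ in~$P$, there is a finite-dimensional complex representation~$\rho$ of~$P$, ramified along finitely many walls, with $\rho(g) \ne 1$.
\end{lemma}

\begin{proof}
The map~$\iota$ sends a meridian of a wall of~$W$ to a product of meridians of walls of~$\tilde W$. By~(b), each of the latter walls determines the former. So it is enough to find a representation of~$\tilde P$ that is ramified along finitely many walls and is nontrivial on $\tilde g = \iota(g)$.

For each wall~$\beta$, half the sum of the exponents of the letters that cross~$\beta$ defines a homomorphism $\ell_\beta : \tilde P \to \ZZ$, ramified along~$\beta$ only. We may therefore assume $\ell_\beta(\tilde g) = 0$ for all~$\beta$.

By Lemma~\ref{Layers}, $\tilde g$ acts nontrivially on~$\VV$. By~(d), it moves an element of the global basis. So it acts nontrivially at $q = 1$ on the dual lattice, hence on $\bigotimes_m\mathcal U(\nn)$, hence on~$\NN^\ZZ$. Each term of the image of a sequence depends on finitely many terms of that sequence, so $\tilde g$ moves a sequence of some period~$n$. It thus acts nontrivially on~$\NN^n$, and on its distributions~$\mathcal U(\nn)^{\otimes n}$. There, $\sigma_i$ is given by~\eqref{Regroup} with $q = 1$ and $m \in \ZZ/n\ZZ$.

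For $w \in \tilde W$, give a root vector of~$\nn$ of weight~$\beta$ the \emph{$w$-size} $|\Ht(w\beta)|$. Let $L_w \subseteq \mathcal U(\nn)^{\otimes n}$ be spanned by the products of root vectors of total $w$-size at most~$k$. This space is finite-dimensional. Size is subadditive under brackets, so $L_w$ is spanned by the ordered monomials of size at most~$k$, for any chosen order. Placing $f_i$ last, and then first, we find $\sigma_iL_{ws_i} = L_w$. Hence $\tilde P$ preserves~$L_1$, and $\tilde g$ acts nontrivially on it if $k$ is large.

If $|\Ht(w\alpha_i)| > k$, then $L_w$ is contained in~$\mathcal U(\nn_i)^{\otimes n}$. There $\sigma_i^2$ acts as~$\tau_i^2$, which is the scalar $(-1)^{\IP\mu{\alpha_i}}$ in total weight~$\mu$. Decompose~$L_1$ according to the class of~$\mu$ modulo twice the root lattice. On these classes $\sigma_i$ acts as~$s_i$, so $\tilde P$ preserves each summand. On the summand of~$\mu$, a meridian of a wall~$\beta$ with $|\Ht\beta| > k$ acts by~$(-1)^{\IP\mu\beta}$. Multiply the action on this summand by the character $\prod_\beta(-1)^{\IP\mu\beta\ell_\beta}$. The result is unramified along all these walls, and its value on~$\tilde g$ is unchanged.
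\end{proof}

We can now prove Theorem~\ref{Main}. Let $A$ be affine-free and let $g \ne 1$. If $\bar g \ne 1$, then $g$ survives in some $W/W(N)$. Otherwise, take $\rho$ from Lemma~\ref{Ramified}. Let $F$ consist of the roots of the walls along which it is ramified, and let $U$ be their span. Let $Y$ be the vertex~$1$, and choose $r$ so that $X_r(Y)$ contains the path of a word for~$g$. Let $r'$ be as in Proposition~\ref{Extend}, and take $N$ large.

Lemma~\ref{FromHom} gives a connection on the finite complex~$X_{r'}(Y)$ for which our word has holonomy~$\rho(g)$. Its values generate a finitely generated linear group. By Mal'cev's theorem, we can project them to a finite group~$Q$ in which $\rho(g)$ survives. The resulting connection is periodic, with respect to the trivial subgroup. Proposition~\ref{Extend} and Lemma~\ref{ToHom} now give a finite index subgroup of~$A$ that contains~$g$, and a homomorphism from it to~$Q$ that is nontrivial on~$g$. Its kernel has finite index in~$A$ and avoids~$g$. So $A$ is residually finite.

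For $I \subseteq S$, add a generator~$z$ with label~$2$ to the elements of~$I$ and label~$\infty$ to the others. The new group is affine-free, hence residually finite, and it is the amalgam $A *_{A_I} (A_I \times \langle z\rangle)$. Thus $A_I$ is the set of elements of~$A$ that commute with~$z$, which is closed in the profinite topology. \qed

\section{An example}\label{Example}

Consider Coxeter diagrams that are cycles. If each edge has label $3$ or~$\infty$, and at least one has label~$\infty$, the subdiagrams with no infinite label are unions of paths. The group is then of type~FC, and Theorem~\ref{Main} applies. For a long cycle with two distant infinite labels, $A$ contains large braid groups and $W$ contains~$\ZZ^2$.

The triangle with labels $3, 3, 4$ is affine-free but not of type~FC. Here $W$ acts on the hyperbolic plane. Let $F$ consist of the six roots of a subgroup~$\mathfrak S_3$, so that its walls are three lines through a point, and let $U$ be their span. For $N$ large, the $\Lambda_U$-paths that start near this point remain near it. Step~3 of Proposition~\ref{Extend} then closes up the three lines one after the other. While one of them is being closed, the form~$y_0$ freezes the signs along the other two.

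For the triangle with labels $3, 3, 3$ and the same~$F$, the plane is Euclidean. Every wall crosses at least two of the three lines, so $\Lambda_U$ contains all walls and Lemma~\ref{Partner} fails. The translates of the three lines under any finite index subgroup bound triangles, and nothing in the original connection says how to fill these. Treating such flats is what remains to be done for a complete answer to Question~\ref{Ques} along these lines.

\end{document}
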